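# Corks for exotic surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that exotic knotting of surfaces takes place in a 4-ball. Finitely many topologically isotopic smooth surfaces in a compact simply-connected 4-manifold can always be smoothly isotoped so that they agree outside a 4-ball, meet it in planar ribbon surfaces, and are topologically isotopic inside it. There is no hypothesis on genus, orientability, homology class or knot group. For homeomorphic pairs of a simply-connected 4-manifold and a surface we prove a similar theorem with a contractible submanifold in place of the ball. In an arbitrary compact 4-manifold we localize to a 1-handlebody.

## 1. Introduction

This paper is about exotically knotted surfaces, and about how small a region is needed to account for their exotic behaviour.

Let $X$ be a compact, connected, smooth 4-manifold. Surfaces in $X$ are compact and properly embedded. They may be disconnected or nonorientable, and they may have boundary. Isotopies are ambient, and are stationary near $\partial X$. Two smooth surfaces form an *exotic pair* if they are topologically but not smoothly isotopic. Many such pairs are known [FKV88, FS97, Hay20, JMZ21, Miy23].

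The Cork Theorem [CFHS96, Mat96] confines the difference between two smooth structures on a closed simply-connected 4-manifold to a contractible submanifold. Krushkal, Mukherjee, Powell and Warren [KMPW24] proved a counterpart for exotic diffeomorphisms that become trivial after one stabilization. For surfaces, Zhang [Zha26] introduced *surface corks* and found them for particular exotic families. For certain families arising from rim surgery her cork is a 4-ball. To our knowledge it has been open whether every exotic pair of surfaces can be localized to a contractible submanifold.

We show that it can, and that the 4-ball always suffices. A surface is *planar* if it embeds in $\mathbb R^2$. A surface in $B^4$ is *ribbon* if it can be positioned so that the radius has no interior local maximum on it.

**Theorem 1.1** (Surface cork theorem). *Let $X$ be simply-connected, and let $F_0,F_1\subseteq X$ be topologically isotopic smooth surfaces. After smooth isotopies of $F_0$ and $F_1$, there is a smooth 4-ball $B\subseteq\mathring X$ such that:*

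1. *$F_0$ and $F_1$ agree outside $B$;*
2. *$S_i:=F_i\cap B$ is a planar ribbon surface in $B$, for $i=0,1$;*
3. *$S_0$ and $S_1$ are topologically isotopic in $B$, relative to the boundary.*

So every exotic pair arises by replacing a planar ribbon surface in a 4-ball with an exotic copy. The ball contains none of the homology of $X$ and none of the genus of the surfaces. In particular the theorem has content even when $X$ is $S^4$ or $B^4$. Theorem 5.3 gives a single ball for any finite collection of surfaces.

This is special to surfaces. Replacing one smooth ball by another never changes a smooth structure, and there are exotic diffeomorphisms that cannot be supported in a ball [KMPW24, Theorem 1.7].

**Remark 1.2.** Our corks are of the kind in [CFHS96]: a piece is replaced by a topologically equivalent piece with the same boundary. We do not claim that $S_1$ is obtained by regluing $(B,S_0)$ along a diffeomorphism of its boundary, as happens in Zhang's examples.

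Our proof resembles that of [KMPW24] in outline. There, the finger moves in a pseudo-isotopy are placed before the Whitney moves, the data of these moves is confined to a neighborhood of a 2-complex, and this neighborhood is enlarged to a contractible manifold. Here the 1-parameter family is a topological isotopy of a surface, and the finger and Whitney moves record its passage through the 2-skeleton of $X$. Once the moves are reordered, the finger moves can be absorbed into a smooth isotopy of $F_0$ and the Whitney moves into a smooth isotopy of $F_1$. This works because, seen from the appropriate end, each move is guided by an arc, and arcs can be smoothed. What remains is confined to a neighborhood of a graph, which we enlarge to a ball.

The main new step is to extract finger and Whitney moves from an isotopy that is only topological. Powell, Ray and Teichner [PRT20] decompose topological *homotopies* of surfaces into such moves, but their decomposition allows self-intersections, which we cannot afford. We give an argument that uses transversality only for one surface at a time.

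**Remark 1.3.** Other results replace topological isotopies by smooth ones after stabilizing $X$ [Gal24, GOP26], or in the presence of a geometric dual [CK26]. We neither stabilize nor assume duals. The nonsmooth part of the isotopy is not removed, but is moved into a standard place.

Exotic surfaces are also studied up to homeomorphism of pairs. The ambient smooth structures may then differ, so a ball cannot suffice.

**Theorem 1.4.** *Let $X_0,X_1$ be compact, simply-connected, smooth 4-manifolds containing smooth surfaces $F_0,F_1$. Let $h\colon (X_0,F_0)\to(X_1,F_1)$ be a homeomorphism that is a diffeomorphism near the boundary. Then there are a compact, contractible, smooth submanifold $C\subseteq \mathring X_0$ meeting $F_0$ in a planar surface, and a homeomorphism $h'\colon (X_0,F_0)\to(X_1,F_1)$ that is a diffeomorphism outside $\mathring C$. As maps $X_0\to X_1$, the homeomorphisms $h$ and $h'$ are isotopic.*

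For other fundamental groups we obtain the following.

**Theorem 1.5.** *Let $X$ be any compact, connected, smooth 4-manifold, and let $F_0,\dots,F_n$ be topologically isotopic smooth surfaces in $X$. After smooth isotopies of the $F_i$, they are related by topological isotopies supported in a connected smooth 1-handlebody $V\subseteq\mathring X$.*

**Question 1.6.** Can $V$ always be taken to be a ball? In Theorem 1.1, can the $S_i$ be taken to be unions of discs?

### Applications of the Surface Cork Theorem

Exotic surfaces in $B^4$ were already known [Hay20, JMZ21]. Theorem 1.1 shows that they account for all exotic surfaces in simply-connected 4-manifolds. It also transfers to $B^4$ any failure of stabilization to remove the exotic behaviour.

**Corollary 1.7.** *Let $F_0,\dots,F_n$ be topologically isotopic smooth surfaces in a compact, simply-connected, smooth 4-manifold $X$. Then some link in $S^3$ bounds topologically isotopic planar ribbon surfaces $S_0,\dots,S_n\subseteq B^4$ with the following property. Let $N$ be a closed, connected, smooth 4-manifold and let $k\ge0$. If $S_i$ and $S_j$ become smoothly isotopic in $B^4\#N$ after adding $k$ tubes to each, then so do $F_i$ and $F_j$ in $X\#N$.*

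**Organization.** Section 2 collects the results that we quote. Section 3 analyzes a topological isotopy relative to a fixed surface. Section 4 proves Theorem 1.5, Section 5 proves Theorem 1.1, and Section 6 proves Theorem 1.4. Section 7 proves Corollary 1.7 and gives examples.

## 2. Tools from topological 4-manifold theory

An isotopy is *rel $A$* if it is stationary on a neighborhood of $A$. We use the same letter for an isotopy and its final homeomorphism. Corners are smoothed without comment.

### 2.1. Transversality, fragmentation and smoothing

**Theorem 2.1.** *The following hold in smooth 4-manifolds.*

**(T1)** *Let $F$ be a locally flat surface, and let $N$ be a compact smooth submanifold of dimension 2 or 3. Suppose that near a closed set $A\supseteq\partial N$, the surface $F$ is smooth and transverse to $N$ and $\partial N$. Then there is an isotopy rel $A$, supported in any given neighborhood of $F\cap N$, after which $F$ is smooth near $N$ and transverse to $N$. Likewise, two locally flat arcs that meet only in their interiors can be separated by an isotopy supported near their intersection.*

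**(T2)** *Given an open cover, every compactly supported isotopy is a finite composition of isotopies, each compactly supported in a member of the cover.*

**(T3)** *Let $c$ be a topological embedding of $D^1\times\mathbb R^3$ that is smooth near $\partial D^1\times\mathbb R^3$. After an isotopy compactly supported in the interior of its image, $c$ is smooth near $D^1\times 0$.*

**(T4)** *Let $f\colon(U,E)\to(U',E')$ be a homeomorphism between pairs consisting of a smooth 4-manifold and a smooth surface, smooth near the boundary. Let $K\subseteq E$ be compact. After a compactly supported isotopy of $U'$ that preserves $E'$, the map $f$ is smooth near $K$.*

For embeddings and homeomorphisms, "smooth near" means a local diffeomorphism there.

Part (T1) is Quinn's transversality theorem [Qui88], [FQ90, Theorem 9.5A]. That theorem makes $F$, near $N$, a union of normal fibres over a locally flat submanifold of $N$ of dimension at most one. This submanifold can be smoothed within $N$, which makes $F$ smooth near $N$.

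Part (T2) is due to Edwards and Kirby [EK71]. Part (T3) is Quinn's handle smoothing theorem [Qui82], [FQ90, Theorem 8.1A]. Part (T4) follows from the smoothing of surface homeomorphisms and the uniqueness of normal bundles [FQ90, Section 9.3], with the isotopy cut off using [EK71].

### 2.2. Additional handles and barbells

We use two results of [KMPW24]. The first is a form of a lemma from the proof of the Cork Theorem.

**Lemma 2.2** ([KMPW24, Section 3.3]). *Let $Y$ be a compact, simply-connected, smooth 4-manifold. Let $V\subseteq\mathring Y$ be a compact codimension zero submanifold that is homotopy equivalent to a wedge of circles, with $Y\setminus V$ connected. Then $V$ lies in a compact, contractible, smooth submanifold of $\mathring Y$.*

Indeed, the construction in that section adds 1-handles to $V$, and then adds 2-handles along a free basis of the fundamental group.

The second result concerns the barbell diffeomorphisms of Budney and Gabai [BG19], and rests on the classification in [OP22]. Let $Y\cong\natural^m S^2\times D^2$ be the exterior of $m$ disjoint, smooth, properly embedded arcs in $B^4$. A barbell diffeomorphism of $Y$ is obtained by moving one arc around a linking sphere of another. By construction, its extension by the identity is smoothly isotopic to the identity of $B^4$.

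**Theorem 2.3** ([KMPW24, Theorem 1.8]). *The barbell diffeomorphisms generate $\pi_0\operatorname{Homeo}_\partial(Y)$.*

### 2.3. Cobordisms

The next result is used only in Section 6.

**Theorem 2.4.** *Let $Y$ be a compact simply-connected 4-manifold.*

1. *A smooth $h$-cobordism on $Y$ that is a product on the boundary is smoothly a product outside a sub-$h$-cobordism between compact contractible submanifolds [CFHS96]. This product structure extends topologically over the sub-$h$-cobordism [Fre82, FQ90].*
2. *A homeomorphism of $Y$ that is topologically pseudo-isotopic to the identity rel boundary is topologically isotopic to the identity rel boundary [Per86, Qui86, GGHKP23].*

## 3. The structure of a topological isotopy

Throughout this section, $Y$ is a compact topological 4-manifold with smooth structures $\sigma_0,\dots,\sigma_n$. For Theorems 1.1 and 1.5 these will all be equal.

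Let $M\subseteq Y$ be a surface. Assume that the $\sigma_i$ agree near $M\cup\partial Y$, and that in this common structure $M$ is smooth with trivial normal bundle. All other surfaces in this section are locally flat. Near $\partial Y$ they all coincide with one fixed smooth surface that misses $M$.

**Proposition 3.1.** *Let $F_0,\dots,F_n$ be topologically isotopic surfaces, with $F_i$ smooth in $\sigma_i$. Then there are $\sigma_i$-smooth isotopies $d_i$ such that the surfaces $d_i(F_i)$ are topologically isotopic rel $M$.*

### 3.1. Finger moves

**Definition 3.2.** A surface is *regular* if it is smooth near $M$ and transverse to $M$. An *$M$-isotopy* is a topological isotopy of $Y$ that preserves $M$ and restricts to a smooth isotopy of a neighborhood of $M$. Write $[F]$ for the $M$-isotopy class of a regular surface $F$.

Every isotopy rel $M$ is an $M$-isotopy.

**Lemma 3.3.**

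1. *For each $i$, every $M$-isotopy is a composition $b\circ d$, where $d$ is $\sigma_i$-smooth and $b$ is rel $M$.*
2. *Let $\varphi_t$ be a smooth isotopy supported where the $\sigma_i$ agree. If $\varphi_t(F)$ is regular for all $t$, then $[\varphi_1(F)]=[F]$.*

*Proof.* (1) Given an $M$-isotopy $g_t$, the smooth isotopy extension theorem provides a smooth isotopy $d_t$ that agrees with $g_t$ near $M$. Put $b_t=g_td_t^{-1}$.

(2) Let $v_t$ generate $\varphi_t$. By transversality and a partition of unity, there is a smooth time-dependent vector field $u_t$ with three properties: it is tangent to $\varphi_t(F)$, it is supported near $M$ where $\varphi_t(F)$ is smooth, and $v_t+u_t$ is tangent to $M$. The flow of $v_t+u_t$ preserves $M$ and carries $F$ to $\varphi_t(F)$. ∎

In $\mathbb R^4$, with coordinates $(x,y,z,w)$, set
$$M_0=\{z=w=0\},\qquad P=\{y=0,\ z=1\},\qquad \gamma=\{(0,0,z,0): 0\le z\le 1\}.$$
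Fix a smooth function $\beta\colon[0,\infty)\to[0,1]$ with $\beta(0)=1$, with $\beta'<0$ on $[0,1)$, and with $\beta=0$ on $[1,\infty)$. Let
$$P_\varepsilon=\Big\{y=0,\ \ z=1-(1+\varepsilon)\,\beta\big((x^2+w^2)/\varepsilon^2\big)\Big\}.$$
The surface $P_\varepsilon$ is obtained from $P$ by a smooth isotopy supported near $\gamma$. It meets $M_0$ transversely in two points.

**Definition 3.4.** Let $F$ be regular. A *finger chart* for $F$ is a topological embedding $c\colon O\to\mathring Y$ of an open neighborhood $O$ of $\gamma$ such that
$$c^{-1}(M)=O\cap M_0,\qquad c^{-1}(F)=O\cap P,$$
and $c$ is smooth near $c^{-1}(M)$. The *finger move* along $c$ replaces $c(O\cap P)$ by $c(O\cap P_\varepsilon)$, for small $\varepsilon$. Call the resulting regular surface $F^c$, and write $[F]\to[F^c]$.

By Lemma 3.3(2), applied in the model, the class $[F^c]$ does not depend on $\varepsilon$. So we may shrink $O$ at will. If $g$ is an $M$-isotopy, then $gc$ is a finger chart for $g(F)$, and $g(F)^{gc}=g(F^c)$. Hence a finger move out of a class can be performed on any representative of that class.

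Let $\sim$ be the equivalence relation on regular surfaces generated by $M$-isotopies and finger moves. The inverse of a finger move is a Whitney move. Its Whitney disc need not be smooth.

### 3.2. Sweeping across a band

**Lemma 3.5.** *Topologically isotopic regular surfaces are equivalent under $\sim$.*

The idea is that an isotopy supported close to $M$ does not move a parallel copy $M'$ of $M$. Passing between $M$ and $M'$ involves only the intersection of a surface with a fixed smooth 3-manifold.

*Proof.* Let $h$ be an isotopy such that $F$ and $h(F)$ are regular. Choose a smooth tubular neighborhood $M\times\mathbb R^2$ whose closure lies in the region where the $\sigma_i$ agree. Choose a closed collar of $\partial Y$, compatible with this neighborhood, such that $h$ is stationary near the collar and $F$ misses $M\times\mathbb R^2$ within it. Let $Y^\circ$ be the complement of the collar, and let $M^\circ=M\cap Y^\circ$. With $e=(1,0)\in\mathbb R^2$, put
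$$U=M^\circ\times\{|v|<\tfrac12\},\qquad M'=M\times\{e\},\qquad \Sigma=M\times[0,1]e.$$

Choose a smooth isotopy $\tau_t$ that is supported in $M\times\mathbb R^2$, preserves the fibres, and satisfies $\tau_t(p,v)=(p,v-te)$ for $p\in M^\circ$ and $|v|\le2$. Write $\tau=\tau_1$. Since $\tau^{-1}(M)\cap Y^\circ=M'\cap Y^\circ$, we have:

$(*)$ If an isotopy $k$ is compactly supported in $Y^\circ\setminus M'$, then $\tau k\tau^{-1}$ is an isotopy rel $M$.

All surfaces below agree with $F$ in the collar.

*Step 1. If $G$ is smooth near $M\cup M'$ and transverse to both, then $G\sim\tau(G)$.*

By (T1), there is an isotopy supported in $Y^\circ\setminus(M\cup M')$ that makes $G$ smooth near $\Sigma$ and transverse to $\Sigma$. It does not change $[G]$, and by $(*)$ it does not change $[\tau(G)]$.

Now $G\cap\Sigma$ is a compact smooth 1-manifold. Write $(z,w)$ for the coordinates on $\mathbb R^2$. After a further smooth perturbation, $z$ is a Morse function on $G\cap\Sigma$ with distinct critical values. We may also assume that, near a critical point with value $t_0$,
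$$G=\{y=0,\ z=t_0\pm x^2\}$$
in suitable local coordinates $(x,y)$ on $M$.

The surface $\tau_t(G)$ is smooth near $M$ for all $t$, and it is regular unless $t$ is a critical value. By Lemma 3.3(2), its class is constant between critical values. As $t$ passes a minimum $t_0$, we see the standard smooth model of a finger move. For small $\delta>0$, a finger chart for $\tau_{t_0-\delta}(G)$ is $(x,y,z,w)\mapsto(x,y,(\delta+x^2)z,w)$. As $t$ passes a maximum, we see the same model in reverse. Hence $G\sim\tau(G)$.

*Step 2. If $a$ is an isotopy compactly supported in $U$, and $G$ and $a(G)$ are regular, then $G\sim a(G)$.*

By (T1), there is an isotopy $k$, supported in $Y^\circ\setminus U$, that makes $G$ smooth near $M'$ and transverse to $M'$. It is rel $M$ and commutes with $a$. Replacing $G$ by $k(G)$ therefore changes neither $[G]$ nor $[a(G)]$.

Step 1 now applies to both $G$ and $a(G)$. By $(*)$, the isotopy $\tau a\tau^{-1}$ is rel $M$. Thus
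$$G\ \sim\ \tau(G)\ \sim\ (\tau a\tau^{-1})\tau(G)=\tau(a(G))\ \sim\ a(G).$$

*Step 3. The general case.*

Apply (T2) to the cover $\{U,\ Y^\circ\setminus M\}$ of $Y^\circ$. This gives
$$h=a_rb_r\cdots a_1b_1,$$
where the isotopies $a_j$ are compactly supported in $U$ and the $b_j$ are compactly supported in $Y^\circ\setminus M$. We induct on $r$. The surface $b_1(F)$ is regular, and $[b_1(F)]=[F]$. If $r=1$, Step 2 completes the proof.

Suppose that $r>1$. By (T1), there is an isotopy $k$, compactly supported in $U$ and away from the support of $b_2$, such that $G:=ka_1b_1(F)$ is regular. Step 2 gives $F\sim G$. Since $k$ commutes with $b_2$,
$$h(F)=a_rb_r\cdots(a_2k^{-1})b_2(G).$$
By induction, $G\sim h(F)$. ∎

### 3.3. Performing the finger moves first

**Lemma 3.6.** *If $[F]\to[G_1]$ and $[F]\to[G_2]$, then there is a regular surface $G$ with $[G_1]\to[G]$ and $[G_2]\to[G]$.*

*Proof.* Let $c_1,c_2$ be finger charts for $F$ that define the two moves. We may compose $c_2$ with any $M$-isotopy that preserves $F$.

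If the arcs $c_1(\gamma)$ and $c_2(\gamma)$ have the same endpoint on $M$, move the endpoint of $c_2(\gamma)$ by a smooth isotopy that preserves $M$ and is supported away from $F$. If they have the same endpoint on $F$, move it by an isotopy that preserves $F$ and is supported away from $M$. The arcs now meet only in their interiors, which miss $F\cup M$. By (T1), they can be separated by an isotopy supported away from $F\cup M$.

Shrink the charts so that their images are disjoint, and let $G$ be the result of performing both moves. ∎

**Lemma 3.7.** *Suppose that $F$ is regular and $\sigma_i$-smooth, and that $[F]\to[G]$. Then $[G]$ contains a $\sigma_i$-smooth surface that is $\sigma_i$-smoothly isotopic to $F$.*

*Proof.* Let $c$ be a finger chart for $F$ with $[F^c]=[G]$. It is already smooth near the endpoint of $\gamma$ on $M_0$.

Apply (T4) to the restriction of $c$ to a small ball about the endpoint of $\gamma$ on $P$. This makes $c$ smooth in $\sigma_i$ near that endpoint, by an isotopy that preserves $F$ and is supported away from $M$.

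The part of $\gamma$ where $c$ may still fail to be smooth lies in a subarc with a product neighborhood $D^1\times\mathbb R^3$ that misses $P\cup M_0$. We may choose this neighborhood so that $c$ is smooth near both ends. Apply (T3) to it.

Altogether we have an isotopy $k$ rel $M$ that preserves $F$, such that $kc$ is $\sigma_i$-smooth near $\gamma$. For small $\varepsilon$, the surface $F^{kc}=k(F^c)$ is $\sigma_i$-smooth and $\sigma_i$-smoothly isotopic to $F$. ∎

*Proof of Proposition 3.1.* After $\sigma_i$-smooth isotopies, each $F_i$ is transverse to $M$. By Lemma 3.5, any two of the classes $[F_i]$ are joined by a chain of arrows, pointing in either direction.

Lemma 3.6 replaces a subchain $\cdot\leftarrow\cdot\rightarrow\cdot$ by a subchain $\cdot\rightarrow\cdot\leftarrow\cdot$. After finitely many such replacements, all finger moves in the chain precede all Whitney moves. So any two equivalent classes have a common descendant under $\to$. By induction on $n$, there is a regular surface $G$ with
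$$[F_i]\to\cdots\to[G]\qquad\text{for every } i.$$

Apply Lemma 3.7 along each of these sequences. This gives a $\sigma_i$-smooth surface $F_i^+\in[G]$ that is $\sigma_i$-smoothly isotopic to $F_i$. By Lemma 3.3(1), we have $G=b_id_i'(F_i^+)$, where $d_i'$ is $\sigma_i$-smooth and $b_i$ is rel $M$. The surfaces $d_i'(F_i^+)$ are therefore all topologically isotopic to $G$ rel $M$. ∎

## 4. Topological isotopies are supported in a 1-handlebody

**Proposition 4.1.** *Let $Y$ be a compact 4-manifold with smooth structures $\sigma_0,\dots,\sigma_n$ that agree near a codimension zero submanifold $Z$. Suppose that $Z$ is obtained from a collar of $\partial Y$ by attaching smooth handles of index at most two. Let $F_0,\dots,F_n$ be topologically isotopic surfaces, with $F_i$ smooth in $\sigma_i$. Then, after $\sigma_i$-smooth isotopies of the $F_i$, they are topologically isotopic rel $Z$.*

*Proof.* An isotopy that is smooth and supported near $Z$ is smooth in every $\sigma_i$. We may apply such an isotopy to all the surfaces at once, conjugating the topological isotopies accordingly.

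Let $Z_j$ be the union of the collar and the first $j$ handles. We prove the statement for $Z_j$ by induction on $j$. For $j=0$, expand a thin collar on which the isotopies are stationary.

Suppose that the surfaces are topologically isotopic rel $Z_j$. Put $Y'=\overline{Y\setminus Z_j}$, and let $D^k\times D^{4-k}$ be the next handle. Define
$$M=\begin{cases}D^2\times 0 & \text{if } k=2,\\ D^k\times S^{2-k} & \text{if } k=0,1,\end{cases}$$
where $S^{2-k}\subseteq\mathring D^{4-k}$ is a round sphere through the origin. In each case $M$ is a smooth surface in $Y'$ that has trivial normal bundle and contains the core of the handle.

After a small smooth isotopy, applied to all the surfaces, they are transverse to $\partial Y'$ and miss $\partial M$. Apply Proposition 3.1 in $Y'$. The surfaces become topologically isotopic rel $Z_j\cup M$. Every neighborhood of $Z_j\cup M$ contains a thinner copy of $Z_{j+1}$, and a smooth isotopy supported near $Z$ expands that copy to $Z_{j+1}$. ∎

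*Proof of Theorem 1.5.* Choose a handle decomposition of $X$ relative to $\partial X$ with exactly one 4-handle. Let $Z$ be the union of the collar and the handles of index at most two. The remaining handles, turned upside down, form a connected 1-handlebody $V$. Apply Proposition 4.1. ∎

**Corollary 4.2.** *If $X$ is simply-connected, then $V$ in Theorem 1.5 can be taken to be a smooth 4-ball.*

*Proof.* The handlebody $V$ is a regular neighborhood of a graph. The graph is homotopic into a small ball, and hence by general position it is smoothly isotopic into that ball. So $V$ lies in a smooth ball. ∎

## 5. A cork theorem for topologically isotopic surfaces

Call a smooth ball $B\subseteq\mathring X$ a *common ball* for $F_0,\dots,F_n$ if $\partial B$ is transverse to the surfaces and there are homeomorphisms $h_i$, supported in $\mathring B$, with $h_i(F_0)=F_i$. We write $S_i=F_i\cap B$. By the Alexander trick, the $S_i$ are topologically isotopic in $B$. The definition is symmetric in the surfaces.

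Corollary 4.2 provides a common ball. We now improve it.

**Lemma 5.1** (Puncturing). *Let $B$ be a common ball. Let $\delta$ be a union of disjoint smooth arcs running from $\partial B\setminus S_0$ to $S_0$ and otherwise missing $S_0$. After smooth isotopies of $S_1,\dots,S_n$ in $B$, the complement in $B$ of a thin neighborhood of $\delta$ is a common ball.*

*Proof.* By (T4) and then (T3), we can make each $h_i$ smooth near $S_0\cup\delta$ without changing $h_i(S_0)$.

A thin neighborhood $\nu\delta$ is a union of half-balls attached to $\partial B$. It can be shrunk smoothly within itself into a collar on which $h_i$ is the identity. Hence $h_i|_{\nu\delta}$ is smoothly isotopic to the inclusion.

By isotopy extension, there is a smooth isotopy $d_i$ of $B$ such that $d_ih_i$ is the identity near $\nu\delta$. Replace $h_i$ by $d_ih_i$ and $S_i$ by $d_i(S_i)$. The complement of $\nu\delta$ in $B$ is again a ball. ∎

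This operation removes one open disc from each $S_i$ for each arc.

**Lemma 5.2** (Removing genus). *Let $B$ be a common ball such that $S_0$ has no closed components. After smooth isotopies of the surfaces in $B$, there is a common ball in $B$ that meets them in planar surfaces.*

*Proof.* Choose a union $\alpha$ of disjoint, smooth, properly embedded arcs that cut $S_0$ into discs. By (T4), assume that each $h_i$ is smooth near $S_0$.

Homotopic arcs in a 4-manifold are smoothly isotopic. So after composing $h_i$ with a smooth isotopy, and moving $S_i$ accordingly, we may assume that $h_i$ fixes $\alpha$ pointwise. On the normal bundle of each arc, the derivative of $h_i$ then defines an element of $\pi_1SO(3)\cong\mathbb Z/2$.

This element is trivial. To see this, close up the arc to a circle, using an arc in a collar of $\partial B$ on which $h_i$ is the identity. If the element were nontrivial, $h_i$ would interchange the two framings of this circle. It would then induce a homeomorphism between the results of the two surgeries, namely $B\#(S^2\times S^2)$ and $B\#(S^2\mathbin{\widetilde\times}S^2)$. This is impossible, since one intersection form is even and the other is odd.

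After a further smooth isotopy, each $h_i$ is therefore the identity near a thin neighborhood $\nu\alpha$. Put
$$Y=\overline{B\setminus\nu\alpha}\cong\natural^mS^2\times D^2.$$
Then $S_0\cap Y$ is a union of discs.

By Theorem 2.3, there is a product $\phi_i$ of barbell diffeomorphisms and their inverses such that $\phi_ih_i$ is topologically isotopic to the identity in $Y$. Since $\phi_i$ is smoothly isotopic to the identity in $B$, we may replace $S_i$ by $\phi_i(S_i)$. The surfaces now agree outside $Y$ and are topologically isotopic in $Y$.

The manifold $Y$ is simply-connected, so Corollary 4.2 gives a common ball inside $Y$. This ball meets each surface in a compact subsurface of a union of discs, which is planar. ∎

Theorem 1.1 is the case $n=1$ of the following result.

**Theorem 5.3** (Surface cork theorem for finite collections). *Let $F_0,\dots,F_n$ be topologically isotopic smooth surfaces in a compact, simply-connected, smooth 4-manifold. After smooth isotopies, they have a common ball $B$ such that every $F_i\cap B$ is a planar ribbon surface in $B$.*

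*Proof.* Start with a common ball from Corollary 4.2. Use Lemma 5.1 to puncture every closed component of $S_0$, and then apply Lemma 5.2. The $S_i$ are now planar, and further punctures keep them planar.

Fix $j$, and make the radius a Morse function on $S_j$. Choose disjoint arcs that ascend from the interior local maxima of $S_j$ to $\partial B$ and otherwise miss $S_j$. Apply Lemma 5.1 to these arcs, with $S_j$ in the role of $S_0$. This removes the maxima, so $S_j$ becomes ribbon. The other surfaces change by smooth isotopies and by punctures.

It remains to check that puncturing a ribbon surface $S$ leaves it ribbon. The exterior of $S$ has a handle decomposition with handles of index at most two. Hence
$$\pi_1(\partial B\setminus\partial S)\to\pi_1(B\setminus S)$$
is surjective. So an arc from $\partial B$ to $S$ is homotopic, with its ends free to move on $\partial B\setminus\partial S$ and on $S$, to a short standard arc near $\partial S$. By general position it is isotopic to such an arc. Puncturing along the short arc adds a trivial band to $S$ and creates no maximum.

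We can therefore make $S_0,\dots,S_n$ ribbon one at a time. ∎

## 6. A cork theorem for homeomorphic pairs

*Proof of Theorem 1.4.* By (T4), assume that $h$ is smooth near $F_0$. Choose a graph $\Gamma\subseteq F_0$ such that the complement in $F_0$ of a regular neighborhood of $\Gamma\cup\partial F_0$ is a union of discs.

Let $Y$ be the complement in $X_0$ of a thin neighborhood of $\Gamma\cup\partial X_0$ on which $h$ is smooth. Then $Y$ is simply-connected, and $E:=F_0\cap Y$ is a union of discs. Let $\sigma_0$ be the given smooth structure on $Y$, and let $\sigma$ be the structure pulled back by $h$. These agree near $\partial Y$, and $E$ is smooth in both.

We first localize the difference between the two smooth structures. Put $\sigma_0$ on $Y\times\{0\}$, put $\sigma$ on $Y\times\{1\}$, and put the product structure on $\partial Y\times I$. The only obstruction to extending this over the 5-manifold $Y\times I$ is the Kirby–Siebenmann class [KS77], which lies in
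$$H^4(Y\times I,\partial(Y\times I);\mathbb Z/2)\cong H_1(Y;\mathbb Z/2)=0.$$
So we obtain a smooth $h$-cobordism.

Theorem 2.4(1) gives a new topological product structure on this $h$-cobordism. Its top end is a homeomorphism $f\colon(Y,\sigma_0)\to(Y,\sigma)$ that is pseudo-isotopic to the identity and is smooth outside a compact contractible submanifold $C_0\subseteq\mathring Y$. By Theorem 2.4(2), $f$ is topologically isotopic to the identity. Put
$$\sigma_1=f^*\sigma,\qquad E_0=E,\qquad E_1=f^{-1}(E).$$
Then $E_i$ is $\sigma_i$-smooth, and $E_0$ and $E_1$ are topologically isotopic. After enlarging $C_0$ by a collar, $\sigma_0$ and $\sigma_1$ agree near $\overline{Y\setminus C_0}$.

Next we localize the isotopy. The manifold $\overline{Y\setminus C_0}$ is connected and has $\partial C_0$ as a boundary component. So it has a handle decomposition relative to $\partial Y$ without 4-handles. Let $Z$ be the union of the collar and the handles of index at most two. Then $Z$ is connected, and $V:=\overline{Y\setminus Z}$ is obtained from $C_0$ by attaching 1-handles.

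By Proposition 4.1, there are $\sigma_i$-smooth isotopies $d_i$, and a topological isotopy $g$ supported in $\mathring V$, such that
$$g\,d_0(E_0)=d_1(E_1).$$
The manifold $V$ is homotopy equivalent to a wedge of circles and has connected complement. By Lemma 2.2, it lies in a compact, contractible, $\sigma_0$-smooth submanifold $V^+\subseteq\mathring Y$. We may assume that $\partial V^+$ is transverse to $d_0(E_0)$.

Put $C=d_0^{-1}(V^+)$, and define
$$h'=h\circ f\circ d_1^{-1}\circ g\circ d_0$$
on $Y$. Extend $h'$ by $h$ over the rest of $X_0$. Then $h'(F_0)=F_1$, and $h'$ is isotopic to $h$.

Outside $\mathring V^+$ we have $g=\mathrm{Id}$ and $\sigma_0=\sigma_1$. Hence $h'$ is a diffeomorphism outside $\mathring C$. Finally, $F_0\cap C$ is a subsurface of the union of discs $E$, so it is planar. ∎

## 7. Examples

*Proof of Corollary 1.7.* Take $B$ and the $S_i$ from Theorem 5.3. The complement of a surface in $X$ is connected, so we may form the connected sum with $N$ inside $B$, away from the surfaces. Tubes added in $B\#N$ are tubes in $X\#N$. An isotopy of $B\#N$ extends by the identity to $X\#N$. ∎

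**Example 7.1** (Rim surgery). Fintushel and Stern [FS97] constructed infinite exotic families of closed surfaces with simply-connected complements. By Theorem 5.3, any finitely many members of such a family differ only by topologically isotopic planar ribbon surfaces in one ball. The ball can be chosen in this way even though rim surgery is performed along a homologically essential curve on the surface.

**Example 7.2** (Nonorientable surfaces). Miyazawa [Miy23] constructed infinitely many exotic projective planes in $S^4$. Removing a small ball turns them into Möbius bands in $B^4$. Theorem 5.3 does more: for any finitely many of them, it confines their differences to planar, and in particular orientable, ribbon surfaces.

**Example 7.3** (Stabilization). Lin and Mukherjee [LM21] found an exotic pair of surfaces in a punctured $K3$ surface that remains exotic after connected sum with $S^2\times S^2$. By Corollary 1.7, this pair comes from an exotic pair of planar ribbon surfaces in $B^4$ that remains exotic in $B^4\#(S^2\times S^2)$.

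## References

[BG19] R. Budney and D. Gabai, *Knotted 3-balls in $S^4$*, arXiv:1912.09029.

[CFHS96] C. L. Curtis, M. H. Freedman, W. C. Hsiang and R. Stong, *A decomposition theorem for $h$-cobordant smooth simply-connected compact 4-manifolds*, Invent. Math. 123 (1996), 343–348.

[CK26] J. C. Cha and B. Kim, *Smoothing topological isotopy of surfaces in 4-manifolds with a boundary geometric dual*, arXiv:2609.28598.

[EK71] R. D. Edwards and R. C. Kirby, *Deformations of spaces of imbeddings*, Ann. of Math. 93 (1971), 63–88.

[FKV88] S. M. Finashin, M. Kreck and O. Ya. Viro, *Non-diffeomorphic but homeomorphic knottings of surfaces in the 4-sphere*, Lecture Notes in Math. 1346, Springer, 1988, 157–198.

[FQ90] M. H. Freedman and F. Quinn, *Topology of 4-manifolds*, Princeton University Press, 1990.

[Fre82] M. H. Freedman, *The topology of four-dimensional manifolds*, J. Differential Geom. 17 (1982), 357–453.

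[FS97] R. Fintushel and R. J. Stern, *Surfaces in 4-manifolds*, Math. Res. Lett. 4 (1997), 907–914.

[Gal24] D. A. P. Galvin, *The Casson–Sullivan invariant for homeomorphisms of 4-manifolds*, arXiv:2405.07928.

[GGHKP23] D. Gabai, D. Gay, D. Hartman, V. Krushkal and M. Powell, *Pseudo-isotopies of simply connected 4-manifolds*, arXiv:2311.11196.

[GOP26] D. Galvin, P. Orson and M. Powell, *Smooth stable isotopy of topologically isotopic surfaces*, arXiv:2606.06299.

[Hay20] K. Hayden, *Exotically knotted disks and complex curves*, arXiv:2003.13681.

[JMZ21] A. Juhász, M. Miller and I. Zemke, *Transverse invariants and exotic surfaces in the 4-ball*, Geom. Topol. 25 (2021), 2963–3012.

[KMPW24] V. Krushkal, A. Mukherjee, M. Powell and T. Warren, *Corks for exotic diffeomorphisms*, arXiv:2407.04696.

[KS77] R. C. Kirby and L. C. Siebenmann, *Foundational essays on topological manifolds, smoothings, and triangulations*, Princeton University Press, 1977.

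[LM21] J. Lin and A. Mukherjee, *Family Bauer–Furuta invariant, exotic surfaces, and Smale conjecture*, arXiv:2110.09686.

[Mat96] R. Matveyev, *A decomposition of smooth simply-connected $h$-cobordant 4-manifolds*, J. Differential Geom. 44 (1996), 571–582.

[Miy23] J. Miyazawa, *A gauge theoretic invariant of embedded surfaces in 4-manifolds and exotic $P^2$-knots*, arXiv:2312.02041.

[OP22] P. Orson and M. Powell, *Mapping class groups of simply connected 4-manifolds with boundary*, arXiv:2207.05986.

[Per86] B. Perron, *Pseudo-isotopies et isotopies en dimension quatre dans la catégorie topologique*, Topology 25 (1986), 381–397.

[PRT20] M. Powell, A. Ray and P. Teichner, *The 4-dimensional disc embedding theorem and dual spheres*, arXiv:2006.05209.

[Qui82] F. Quinn, *Ends of maps. III: Dimensions 4 and 5*, J. Differential Geom. 17 (1982), 503–521.

[Qui86] F. Quinn, *Isotopy of 4-manifolds*, J. Differential Geom. 24 (1986), 343–372.

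[Qui88] F. Quinn, *Topological transversality holds in all dimensions*, Bull. Amer. Math. Soc. 18 (1988), 145–148.

[Zha26] C. Zhang, *Exotic surfaces in 4-manifolds and surface corks*, arXiv:2604.27545.
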